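# Width, Regularity and Positive Scalar Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension $n-1\ge5$ that carries no metric of positive scalar curvature. We show that if a complete metric on $M\times\mathbb R$ has scalar curvature at least $n(n-1)$ on a neighborhood of $M$ of width $d$, then its scalar curvature is less than $-n(n-1)\tan^2(nd/4)$ somewhere. This optimal bound was known under an index-theoretic hypothesis or in low dimensions. It implies Gromov's band width conjecture, two conjectures of Rosenberg and Stolz, and Rosenberg's $S^1$-stability conjecture for all such $M$. The proof removes the singularities of $\mu$-bubbles by adding to the area a small term which destabilizes singular cones and nearly preserves the monotonicity formula.

## 1 Introduction

Positive scalar curvature (psc) is expected to pass from a long cylinder to its cross-section. The following two conjectures make this precise.

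**Conjecture 1.1** (Gromov [11, Section 11.12, Conjecture C]). *Let $M$ be a closed manifold of dimension $n-1\ge5$ without a psc metric. If $V=M\times[-1,1]$ has $\operatorname{scal}\ge n(n-1)$, then the distance $\operatorname{width}(V)$ between its two ends is at most $2\pi/n$.*

**Conjecture 1.2** (Rosenberg–Stolz [20, Section 7]). *For such $M$, there is no complete psc metric on $M\times\mathbb R$ and no complete uniformly psc metric on $M\times\mathbb R^2$.*

Either one implies Rosenberg's $S^1$-stability conjecture [19, Conjecture 1.24], which says that $M\times S^1$ has no psc metric. All three fail for $\dim M=4$; see [19, 14].

For spin manifolds with non-vanishing Rosenberg index, the statements on bands and on $M\times\mathbb R$ are due to Cecchini [4, 5] and Zeidler [26]. Zeidler [27, Theorem 1.4] derived both from one upper bound on the infimum of the scalar curvature. He conjectured that a bound of this kind holds for every $M$ without a psc metric [27, Conjecture 7.1]. Using Gromov's $\mu$-bubbles [12], Räde [18] and Cecchini–Räde–Zeidler [6] proved these statements for orientable manifolds in ambient dimension at most $7$. Xu [25] has announced $S^1$-stability under the assumption $\chi(M)=0$.

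The obstacle in higher dimensions is that minimizing hypersurfaces can be singular. Their singularities are known to disappear generically up to ambient dimension $11$ [13, 24, 8, 9]. There are also methods that work in all dimensions [22, 15, 3, 1, 17]. They obstruct psc on particular classes of manifolds, such as enlargeable or rationally essential ones. For an arbitrary $M$, the surgery argument of [18, 6] needs a smooth closed psc hypersurface. We construct one in every dimension and obtain the following result.

**Theorem 1.3.** *Let $X$ be a complete connected Riemannian manifold of dimension $n\ge6$. Let $M\subset X$ be a closed connected two-sided hypersurface such that $\pi_1M\to\pi_1X$ is injective and the universal covers of $M$ and $X$ are both spin or both non-spin. Suppose that $M$ admits no psc metric. If $\operatorname{scal}\ge n(n-1)$ within distance $d/2$ of $M$, where $0<d<2\pi/n$, then*
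$$\inf_X\operatorname{scal}<-n(n-1)\tan^2\Big(\frac{nd}4\Big).$$

The constant is optimal (Remark 6.1). The condition on universal covers is automatic if $X$ is spin or $X=M\times\mathbb R$, and it cannot be omitted [6].

**Corollary 1.4.** *Conjectures 1.1 and 1.2 hold, the former with strict inequality. A closed manifold $M$ of dimension at least $5$ admits a psc metric if and only if $M\times S^1$ does.*

The geometric input is the next theorem, which is known for $n\le7$ [12, 18]. Mean curvatures of boundaries refer to the outer normal.

**Theorem 1.5.** *Let $V$ be a compact Riemannian manifold of dimension $n\ge4$ with $\partial V=\partial_-V\sqcup\partial_+V$. Suppose that $h\in C^\infty(V)$ satisfies*
$$\operatorname{scal}+\tfrac n{n-1}h^2-2|\nabla h|>0\ \text{ on }V,\qquad H>\pm h\ \text{ on }\partial_\pm V.$$
*Then $\partial_-V$ and $\partial_+V$ are separated by a smooth closed hypersurface which admits a psc metric.*

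To prove it, we minimize the $\mu$-bubble functional plus a small non-local term $\Psi$. The link of a singular cone has more unstable directions than translations account for. The term $\Psi$ places a sharp ridge across such a direction, so that a minimizer cannot be nearly conical at a singular point. On the other hand, $\Psi$ acts essentially on thin neighborhoods of the spheres around the axis of the cone. It therefore hardly disturbs the monotonicity formula, which forces a minimizer to be nearly conical at most scales. A ridge may create new cones with fewer symmetries. These are removed by further ridges of much smaller height, and $n+1$ levels suffice.

Several ingredients have well-known antecedents. The instability of links goes back to Simons [23], and we use approximate symmetries in the spirit of Cheeger–Naber [7]. The Hardy inequality in Section 5 is of the kind Lohkamp uses in his approach to singularities [15]. The final conformal change is that of Schoen–Yau [21], and Section 6 follows [27, 6].

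## 2 Cones and approximate symmetries

Put $m=n-1$. We use the regularity and compactness theory of almost minimizing boundaries [16] freely. In this section, implicit constants depend only on $n$.

Measurable sets $\Omega\subset\mathbb R^n$ are identified with their characteristic functions. We write $P$ for the perimeter, $P'(\Omega)[\Xi]$ for its first variation, $\mu$ for the perimeter measure and $\nu$ for the outer normal. For a function or measure $u$, let
$$\|u\|=\int(1+|X|)^{-n-2}|u|,\qquad\langle k,u\rangle=\int ku.$$
The expression $\langle k,\Xi\cdot\nu\,\mu\rangle=\int_\Omega\operatorname{div}(k\Xi)$ makes sense for every measurable $\Omega$.

### 2.1 Approximate symmetries

Let $\mathfrak g$ be the space of vector fields $Z(X)=tX+b$, with $|Z|^2=t^2+|b|^2$. Define
$$N(Z)=N_\Omega(Z)=\sup_{|s|\le1}\|e^{sZ}\Omega-\Omega\|.$$
For bounded $Z,Z'$, for $0\le t\le1$, and for $\varphi$ supported in a fixed ball,
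$$N(Z+Z')\lesssim N(Z)+N(Z'),\quad tN(Z)\lesssim N(tZ)\le N(Z),\quad|N_\Omega(Z)-N_{\Omega'}(Z)|\lesssim\|\Omega-\Omega'\|,\tag{2.1}$$
$$|\langle\varphi,Z\cdot\nu\,\mu\rangle|\lesssim\|\varphi\|_{C^1}N(Z),\qquad N(Z)\lesssim\|Z\cdot\nu\,\mu\|.\tag{2.2}$$
For the first inequality in (2.1), note that every subspace of $\mathfrak g$ is a subalgebra. Thus $e^{s(Z+Z')}=e^{s_1Z}e^{s_2Z'}$ with $s_i=O(s)$ for small $s$. For the first one in (2.2), put $f(s)=\langle\varphi,e^{sZ}\Omega\rangle$. Both $f(1)-f(0)$ and $f'(s)-f'(0)$ are $O(\|\varphi\|_{C^1}N(Z))$, hence so is $f'(0)$. The others are immediate. A change of coordinates by a similarity from a fixed compact set changes $\|\cdot\|$ and $N$ by bounded factors.

### 2.2 Models

A *model* is a pair $(\mathbf C,L)$ of the following kind. The set $\mathbf C$ is a non-trivial perimeter minimizer in $\mathbb R^n$ other than a half-space. The affine subspace $L$ meets the closed unit ball, and $\mathbf C$ is invariant under dilations about all points of $L$. The models form a compact space.

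Let $j=\dim L$. We use coordinates $(y,z)\in\mathbb R^j\times\mathbb R^{d+1}$ centered at the point of $L$ nearest to $0$, and put $\rho=|z|$ and $\omega=z/\rho$. The *base* is the half-space of pairs $(y,\rho)$, with measure $dq=\rho^{d-1}d\rho\,dy$. The spheres over its points are the *fibers*. The fields $Z_0=(y,z)$ and $Z_\alpha=\partial_{y_\alpha}$ span a subspace $E_L$, and $\mathfrak g=E_L\oplus L^\perp$. On the link $\Gamma=\partial\mathbf C\cap S^d$, consider
$$Q(\psi)=\int_\Gamma|\nabla\psi|^2-(|A|^2+d-1)\psi^2.$$

**Lemma 2.1.** *There are $c_0=c_0(n)>0$ and, for each model, a smooth function $\vartheta$ on $S^d$ vanishing near $\operatorname{sing}\Gamma$, such that $\psi_a=\vartheta\cdot(a_0+a'\cdot\omega)$ satisfies*
$$Q(\psi_a)\le-c_0|a|^2\qquad\text{for all }a=(a_0,a')\in\mathbb R^{d+2}.$$
*The choice of $\vartheta$ is continuous in the model and compatible with similarities.*

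*Proof.* As $\Gamma$ is stationary, linear functions $l$ satisfy $\int l=0$ and $\int|\nabla l|^2=(d-1)\int l^2$. So for $\psi=a_0+l$,
$$\int|\nabla\psi|^2-(\min\{1,|A|^2\}+d-1)\psi^2=-\int\min\{1,|A|^2\}\psi^2-(d-1)a_0^2|\Gamma|.$$
This is negative for $a\ne0$, because $A\not\equiv0$, whereas $A$ vanishes on any open piece of $\Gamma$ inside an equator. By compactness and Fatou's lemma it is at most $-2c_0|a|^2$.

It therefore suffices that $0\le\vartheta\le1$ and that $\int|\nabla\vartheta|^2+(1-\vartheta)$ is small. Such cutoffs exist since $\operatorname{sing}\Gamma$ has codimension at least $7$. Extended to $S^{n-1}$, a cutoff for one model also serves for nearby models, and the requirements are convex. Now use a partition of unity on the space of models with $0\in L$, and average over $O(n)$. ∎

Let $\psi_a^*=-(\Delta_\Gamma+|A|^2+d-1)\psi_a$, and let $\mathbf n$ be the outer normal of $\Gamma$. Extend $\psi_a,\psi_a^*,\mathbf n$ from $\Gamma$ along normal geodesics to a thin tube around $\Gamma\cap\operatorname{supp}\vartheta$ in $S^d$, and cut off the two functions inside the tube. We regard all three as functions of $\omega$ on $\mathbb R^n\setminus L$. The *zone* of the model consists of the points with $|y|\le2$, $\frac12\le\rho\le3$ and $\omega$ in the tube. The width of the tube and all $C^k$ bounds are uniform.

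Let $\mathcal Q=\{|y|\le1,\ 1\le\rho\le2\}$. For small $\theta$ and $q\in\mathcal Q$, let $\chi_q$ be a standard bump function on the base with center $q$, width $\theta$ and integral $1$. Define $\Xi_q,k_q,\varphi_\alpha$ by
$$\Xi_q=\chi_q\rho\psi_a\mathbf n,\qquad k_q=\chi_q\psi_a^*/\rho,\qquad-\rho\psi_a\nabla\chi_q=\sum_{\alpha=0}^j\varphi_\alpha Z_\alpha.$$
Each $\varphi_\alpha$ is $\psi_a$ times a function on the base. Fix also a bump function $\chi_*$ on $\mathcal Q$ with integral $1$. For $\mathbf b=(b_0,\dots,b_j)\in(L^\perp)^{j+1}$ and $b\in L^\perp$, put
$$K_{\mathbf b}(\Omega)=\sum_\alpha\langle\varphi_\alpha,(Z_\alpha+b_\alpha)\cdot\nu\,\mu\rangle,\qquad\Theta_a(b)=\langle\chi_*\psi_a,b\cdot\nu\,\mu\rangle.$$
For a normal displacement $\rho v$, the second variation of $\partial\mathbf C$ is $\int\big(\rho^2\|\nabla_{y,\rho}v\|^2_{L^2(\Gamma)}+Q(v)\big)dq$. By polarization, the function
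$$\Omega\longmapsto P'(\Omega)[\Xi_q]-\langle k_q,\Omega\rangle-K_0(\Omega)\tag{2.3}$$
on normal graphs over $\partial\mathbf C$ has vanishing differential at $\mathbf C$.

## 3 The penalized perimeter

### 3.1 Parameters and weights

We first choose a large $\Lambda=\Lambda(n)$ and then a small $\tau$. Fix a smooth even function $\beta\le0$ which is non-increasing on $[0,\infty)$, constant outside a compact set, and satisfies
$$\beta''=-\Lambda\text{ on }[-1,1],\qquad\beta''\le\tau\text{ on }\mathbb R.$$
Its first three derivatives can be bounded in terms of $\Lambda$ alone.

Next, for the *levels* $\ell=1,\dots,n+1$ in turn, we choose
$$\delta_\ell/\delta,\quad\theta_\ell,\quad\kappa_\ell,\quad\varepsilon_\ell,\quad I_\ell,\quad R_\ell/\delta,\quad\Delta_\ell/\delta$$
in this order. We take $\delta_1=\delta$. Every other ratio is very large, and each $\theta_\ell,\kappa_\ell,\varepsilon_\ell$ very small, in terms of everything chosen before it. The finite set $I_\ell$ consists of triples $i=(\mathbf C,L,a)$. Here the model runs through a sufficiently fine net of all models, and $a$ through a sufficiently fine net of the unit sphere in $\mathbb R^{d+2}$. Last, we choose $\delta$ very small and an integer $T\ge(\tau\delta)^{-2}$. Thus
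$$\delta_1\ll R_1\ll\Delta_1\ll\delta_2\ll\dots\ll\Delta_{n+1}\ll1.$$

From now on, $C$ and implicit constants depend only on $n$ and $\Lambda$. The constant $C_\theta$ may also depend on $\theta_\ell$, and $C_*$ on everything except $\delta$ and $T$. A term $o(1)$ tends to zero with $\varepsilon_\ell$ and $\delta$ for fixed $\theta_\ell$. At level $\ell$, the bump functions $\chi_q$ have width $\theta_\ell$.

For $i\in I_\ell$, let $\mathcal A_i$ consist of the sets $\Omega$ such that:

- **(A1)** $\|\Omega-\mathbf C\|\le\varepsilon_\ell$;
- **(A2)** there are $b_\alpha\in L^\perp$ with $|b_\alpha|\le\varepsilon_\ell$ and $N(Z_\alpha+b_\alpha)\le R_\ell$ for $0\le\alpha\le j$;
- **(A3)** $N(b)\ge\Delta_\ell$ for all unit vectors $b\in L^\perp$;
- **(A4)** $|\Theta_a(b)|\le\varepsilon_\ell N(b)$ for all unit vectors $b\in L^\perp$.

Call $i$ *active* for $\Omega$ if $\operatorname{dist}(\Omega,\mathcal A_i)\le2R_\ell$ with respect to $\|\cdot\|$. Then (A1)–(A4) hold for $\Omega$ up to constant factors. Define
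$$\tilde w_i=\big(1-\operatorname{dist}(\Omega,\mathcal A_i)/R_\ell\big)_+,\qquad w_i=\tilde w_i\Big/\max\Big\{1,\sum_{i'\in I_\ell}\tilde w_{i'}\Big\}.$$
These weights have sum at most $1$ and total Lipschitz constant $O(|I_\ell|/R_\ell)$.

**Lemma 3.1.** *If $i\in I_\ell$ is active, then $\operatorname{dist}(Z,E_L)\lesssim\varepsilon_\ell+N(Z)/\Delta_\ell$ for all unit $Z\in\mathfrak g$.*

*Proof.* Write $Z=Z'+b$, with $Z'$ in the span of the fields in (A2) and $b\in L^\perp$. Then $|b|\Delta_\ell\lesssim N(b)\lesssim N(Z)+R_\ell$ by (A3) and (2.1). ∎

**Lemma 3.2.** *For $i\in I_\ell$ and $q\in\mathcal Q$ there is a $\kappa_\ell$-Lipschitz function $\gamma_{i,q}$ on measurable sets with the following property. Suppose that*

- *$i$ is active for $\Omega$;*
- *$P(\Omega)\le P(\Omega')+\delta^{2/3}|\Omega\triangle\Omega'|$ for variations in small balls centered in the zone;*
- *$|b_\alpha|\le\varepsilon_\ell^{1/2}$ and $N(Z_\alpha+b_\alpha)\le\delta_\ell$ for all $\alpha$.*

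*Then*
$$\langle k_q,\Omega\rangle-\gamma_{i,q}(\Omega)=P'(\Omega)[\Xi_q]-K_{\mathbf b}(\Omega)+O(\kappa_\ell\delta_\ell).$$

*Proof.* For pairs $(\Omega,\mathbf b)$ as in the statement, put $\gamma^0=\langle k_q,\Omega\rangle-P'(\Omega)[\Xi_q]+K_{\mathbf b}(\Omega)$. We show that any two such pairs satisfy
$$|\gamma^0(\Omega,\mathbf b)-\gamma^0(\Omega',\mathbf b')|\le\kappa_\ell(e+\delta_\ell),\qquad e=\|\Omega-\Omega'\|.$$
Then $\gamma_{i,q}=\inf_{(\Omega',\mathbf b')}\big(\gamma^0(\Omega',\mathbf b')+\kappa_\ell\|\cdot-\Omega'\|\big)$ works. If there are no such pairs, take $\gamma_{i,q}=0$.

Consider first the part (2.3). In the zone, the two boundaries are graphs of functions $v,v'$ with $C^{1,1/2}$ norm $o(1)$ and mean curvature at most $\delta^{2/3}$. Compare them locally with the minimal graphs having the same boundary values. This shows that $\nabla^2v$ and $\nabla^2v'$ are each a sum of a term of size $o(1)$ in $L^\infty$ and a term of size $O(\delta^{2/3})$ in $L^2$. The linear equation for $u=v-v'$ gives $\sup|u|\lesssim e+\delta^{2/3}$.

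Since (2.3) has no linear part, its difference is $\int\mathfrak au+\mathfrak b\cdot\nabla u$. The coefficients are compactly supported smooth functions of $v,\nabla v,v',\nabla v'$ and vanish when these do. After integration by parts, the difference is at most $o(1)e+C_\theta\delta^{4/3}$.

It remains to treat $\sum\langle\varphi_\alpha,b_\alpha\cdot\nu\,\mu\rangle$. We claim that
$$|\langle\varphi_\alpha,b\cdot\nu\,\mu\rangle|\le C_\theta\varepsilon_\ell N(b)\qquad(b\in L^\perp,\ |b|\le1).\tag{3.1}$$
By (2.1) we may assume $|b|=1$. Write $\varphi_\alpha$ as a multiple of $\chi_*\psi_a$ plus $\psi_a\rho^{1-d}\operatorname{div}_{y,\rho}(\rho^{d-1}W)$, where $W=\sum W_\iota Z_\iota$ is a vector field on the base supported under the zone. The first part is controlled by (A4). The second equals $\sum\operatorname{div}(W_\iota\psi_aZ_\iota)-W_0\psi_a$. As $\partial_bZ_0=b$, its pairing with $b\cdot\nu\,\mu$ is
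$$\sum_\iota\langle\partial_b(W_\iota\psi_a),Z_\iota\cdot\nu\,\mu\rangle.$$
Substitute $Z_\iota=(Z_\iota+b_\iota)-b_\iota$ with $b_\iota$ from (A2), and exchange $\partial_b$ and $\partial_{b_\iota}$ in the second term. By (2.2), the sum is at most $C_\theta(R_\ell+\varepsilon_\ell N(b))$. Now (A3) gives (3.1).

Finally, $N_\Omega(b_\alpha-b'_\alpha)\lesssim e+\delta_\ell$ by (2.1). So the remaining part of the difference is at most $C_\theta\varepsilon_\ell(e+\delta_\ell)+C_\theta\varepsilon_\ell^{1/2}e$. ∎

### 3.2 The functional

Write similarities as $\sigma X=x_\sigma+r_\sigma O_\sigma X$. Give them the measure $d\sigma=r^{-n-1}dx\,dr\,dO$, and put $\Omega_\sigma=\sigma^{-1}\Omega$. A *cell* of level $\ell$ is a triple $c=(\sigma,i,q)$ with $i\in I_\ell$ and $q\in\mathcal Q$. Integration $dc$ means integration against $r_\sigma^m\,d\sigma\,dq$ and summation over $i$. The cell is active if $i$ is active for $\Omega_\sigma$, and its zone is the image under $\sigma$ of the zone of its model. Put
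$$k_c=r_\sigma^{-n}k_q\circ\sigma^{-1},\quad\Xi_c=r_\sigma^{-m}\sigma_*\Xi_q,\quad\xi_c=\Xi_c\cdot\nu\,\mu,\quad w_c=w_i(\Omega_\sigma).$$
By descending recursion on $\ell$, define
$$G_c=\langle k_c,\Omega\rangle-\gamma_{i,q}(\Omega_\sigma)+\langle F_{>\ell},\xi_c\rangle,\qquad\hat k_c=k_c+B_{>\ell}(\xi_c,\cdot),\qquad f_c=w_c\delta_\ell\beta'(G_c/\delta_\ell),$$
$$F_\ell=\int f_c\hat k_c\,dc,\qquad B_\ell=\int w_c\beta''(G_c/\delta_\ell)\,\hat k_c\otimes\hat k_c\,dc.$$
The subscript $>\ell$ denotes a sum over higher levels. In the formulas for $G_c$ and $\hat k_c$, only cells $c'$ with $\sigma^{-1}\sigma'$ in a fixed compact set $\mathcal K$, specified below, are included.

One should think of $G_c$ as the force in the direction $\psi_a$ that the area of the fiber and the higher levels exert. Up to small errors, $\hat k_c$ is its derivative, and $F_\ell$ and $B_\ell$ are the gradient and Hessian of the $\ell$-th term of
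$$\Psi(\Omega)=\sum_\ell\int\eta(r_\sigma)U_c(\Omega)\,dc,\qquad U_c=w_c\delta_\ell^2\beta(G_c/\delta_\ell)\le0.$$
Here $0\le\eta\le1$ is supported in $[e^{-T},1]$, equals $1$ on $[e^{-3T/4},e^{-T/4}]$, and satisfies $|r\eta'|\lesssim1/T$. Note that $U_{(\sigma,i,q)}(\Omega)=U_{(1,i,q)}(\Omega_\sigma)$.

Take $\sigma=1$. By descending induction, $G_c$ is $C_*$-Lipschitz in $\Omega$, while $\hat k_c$ is bounded by $C_*$ and $C_*/\delta$-Lipschitz in the $C^1$ norm. Hence, for all cells and all measurable sets,
$$|U_c|\le C_*\delta^2,\qquad|U_c(\Omega)-U_c(\Omega')|\le C_*\delta\|\Omega_\sigma-\Omega'_\sigma\|.\tag{3.2}$$
In particular, $\Psi(\Omega')-\Psi(\Omega)$ is defined by an absolutely convergent integral whenever $\Omega\triangle\Omega'$ is bounded. A *minimizer* will mean a set which minimizes $P+\Psi$ under all such variations.

### 3.3 Almost minimality

Call a ball $B_s(x)$ *flat* if $\Omega$ differs there from a half-space by volume at most $\varepsilon_0s^n$, with $\varepsilon_0=\varepsilon_0(n)$ small. The half-space may miss or contain the ball. Suppose that
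$$P(\Omega;B_s)\le P(\Omega';B_s)+\kappa s^m\quad\text{whenever }\Omega\triangle\Omega'\Subset B_s,\tag{3.3}$$
with $\kappa$ small. As $\kappa\to0$, such sets subconverge to perimeter minimizers. De Giorgi's theorem and iteration over scales then show that $\mu$ is Ahlfors regular and that the following holds.

**(F)** If $B_s(x)$ is flat, then so is every ball of radius at most $s/C$ centered in $B_{s/2}(x)$.

Let $c$ be active. By (A1), the balls of radius $r_\sigma/C$ centered in its zone are flat, but some ball of radius $r_\sigma$ at distance $O(r_\sigma)$ is not. By (F), two active cells whose zones meet therefore have comparable scales. We take $\mathcal K$ to contain $\sigma^{-1}\sigma'$ whenever $c$ and $c'$ are joined by a chain of at most $n+2$ such cells. Then the restriction to $\mathcal K$ has no effect for active cells of $\Omega$.

Call $\sigma$ active if some cell $(\sigma,i,q)$ is, and let $S_\sigma$ be the zone of one such cell. We have
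$$\mu(S_\sigma)\gtrsim r_\sigma^m,\qquad\int_{\text{active}}1_{S_\sigma}\,d\sigma\lesssim1,\qquad\text{and so}\qquad\int_{\text{active},\ S_\sigma\subset B_s}r_\sigma^m\,d\sigma\lesssim s^m.\tag{3.4}$$

**Lemma 3.3.** *A minimizer satisfies (3.3) on all balls with $\kappa=C_*\delta$. If $B_s(x)$ is flat, then*
$$P(\Omega)\le P(\Omega')+C_*\delta s^{-1}|\Omega\triangle\Omega'|\quad\text{whenever }\Omega\triangle\Omega'\Subset B_{s/4}(x).$$

*Proof.* Let $\Omega\triangle\Omega'\Subset B_s$. By (3.2) and the decay of the weight in $\|\cdot\|$, the cells with $r_\sigma\ge s/C$ or $x_\sigma\notin B_{2s}$ contribute at most $C_*\delta s^{-1}|\Omega\triangle\Omega'|$ to $\Psi(\Omega')-\Psi(\Omega)$.

For the other cells, $U_c(\Omega')-U_c(\Omega)\le|U_c(\Omega)|$. There are none if $s\le e^{-T}$. For larger $s$ we may assume by induction that (3.3) holds at scales up to $s/2$. Then (3.4) applies to these cells and bounds their contribution by $C_*\delta^2s^m$. The constant in (3.3) does not grow in this induction.

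For the second assertion, (F) shows that the small cells near the variation are inactive for $\Omega$. They contribute nothing positive. ∎

Thus a minimizer has $C^1\cap W^{2,p}$ boundary, for all $p<\infty$, near the center of any flat ball. A point is *singular* if no ball centered at it is flat. In the zone of an active cell, $\partial\Omega$ is a $C^1$-small graph over the model.

### 3.4 Derivatives

Call a set *tame* if it is the image of a minimizer under a similarity and a diffeomorphism sufficiently $C^2$-close to the identity. The description of active cells above remains valid for tame sets. The point of the next lemma is that its implicit constants do not depend on the widths $\theta_\ell$.

**Lemma 3.4.** *Let $\Omega,\Omega'$ be tame, with $e=\|\Omega-\Omega'\|\lesssim\delta_\ell$. Let $c=(\sigma,i,q)$ be an active cell of level $\ell$ with $\sigma$ in a fixed compact set. Let $|u|\le1$ be supported in a fixed bounded set covered by flat balls of radius $\gtrsim1$. Then:*

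1. *$\int|\hat k_c|\,d\mu\lesssim1$, and $\int_{\mathcal Q}|\hat k_c(X)|\,dq\lesssim1$ for every $X$.*
2. *$G_c(\Omega')-G_c(\Omega)=\langle\hat k_c,\Omega'-\Omega\rangle+O(\kappa_\ell e+C_*e^2/\delta)$, and $\int_{\mathcal Q}|G_c(\Omega')-G_c(\Omega)|\,dq\lesssim e$.*
3. *$\int|\hat k_c(\Omega')-\hat k_c(\Omega)|\,d\mu\le C_\theta e/\delta_{\ell+1}$, the left side being zero if $\ell=n+1$.*
4. *$\langle F_\ell(\Omega')-F_\ell(\Omega),u\mu\rangle=B_\ell(\Omega'-\Omega,u\mu)+O(\kappa_\ell e+C_*e^2/\delta)$, and the left side is $O(e)$.*

*Proof.* We descend on $\ell$. By (F), only cells $c'$ with $\sigma'$ in a compact set matter, and they have bounded total weight. Since $\partial\Omega$ is a graph in the zone, $k_c$ and $\Xi_c$ obey the bounds in (1). They are also bounded by $C_\theta$.

For a cell $c'$ of higher level, the induction hypothesis gives
$$\int_{\mathcal Q}|\langle\hat k_{c'},\xi_c\rangle|\,dq'\lesssim1,\qquad\int_{\mathcal Q}|\langle\hat k_{c'},\xi_c\rangle|\,dq\lesssim1.$$
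Inserting these in the definition of $\hat k_c$ proves (1).

In (2), the function $\gamma_{i,q}$ contributes $O(\kappa_\ell e)$, and the change of $\xi_c$ contributes $O(C_*\delta e)$. To the change of $F_{>\ell}$ we apply (4) at the higher levels. For the first assertion take $u=\Xi_c\cdot\nu/C_\theta$, and use $C_\theta\kappa_{\ell'}\le\kappa_\ell$ for $\ell'>\ell$. For the second take the uniformly bounded function $\int_{\mathcal Q}\pm\Xi_c\cdot\nu\,dq$, with suitable signs.

For (3), vary one factor at a time in $\int w_{c'}\beta''\langle\hat k_{c'},\xi_c\rangle\hat k_{c'}\,dc'$. The weights change by $O(|I_{\ell'}|e/R_{\ell'})$. By (2), $\beta''$ changes by $O(e/\delta_{\ell'})$ on average over $q'$. The change of $\hat k_{c'}$ is controlled by (3), and that of $\xi_c$ contributes $O(C_*e)$. Each contribution is at most $C_\theta e/\delta_{\ell+1}$.

For (4), proceed in the same way with the cells of level $\ell$. The weights and $\hat k_c$ contribute $O\big(\delta_\ell(|I_\ell|/R_\ell+C_\theta/\delta_{\ell+1})e\big)$, which is less than $\kappa_\ell e$. By (1) and (2), the factor $\beta'$ gives the main term and the bound $O(e)$. ∎

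By (2) and the choice of $\kappa_\ell$ and $R_\ell$, an active cell with $\sigma=1$ satisfies
$$U_c(\Omega')-U_c(\Omega)=f_c\langle\hat k_c,\Omega'-\Omega\rangle+O\big((w_c+|I_\ell|^{-1})\tau\delta e+C_*e^2\big).\tag{3.5}$$
For an inactive cell, $U_c$ vanishes near $\Omega$.

## 4 Regularity of minimizers

**Theorem 4.1.** *A minimizer of $P+\Psi$ has no singular points.*

Suppose throughout this section that $0$ is a singular point of a minimizer $\Omega$.

### 4.1 Monotonicity

Let $\nu_r=\nu\cdot X/|X|$. For $t\in\mathbb Z$, put
$$D(t)=e^{mt}\int_{e^{-t-1}\le|X|<e^{-t}}\nu_r^2\,d\mu,\qquad\tilde D(t)=\sum_{t'}e^{-|t-t'|}D(t').$$
Both quantities are bounded.

**Proposition 4.2.** $\sum_{t=0}^T\tilde D(t)\lesssim1+\tau^2\delta^2T$.

*Proof.* Let $\zeta$ be a standard cutoff which equals $1$ on $[e^{-T}/C,C]$ and is supported in $[e^{-T}/2C,2C]$. Put $\lambda=\zeta(|X|)|X|^{-m}$ and $Y=\lambda X$. Then
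$$P'(\Omega)[Y]=m\int\lambda\nu_r^2\,d\mu+O(1).\tag{4.1}$$
We move $\Omega$ by the flow of $-Y$ and bound the rate of change of $\Psi$. Differentiation under the integral is justified by (3.2).

For each $(i,q)$, fix a point in the support of $\Xi_q$, and let $X_c$ be its image under $\sigma$. Since $0$ is singular, the zone of an active cell has distance $\gtrsim r_\sigma$ from $0$. So $|X_c|$ is comparable to $s=|x_\sigma|+r_\sigma$.

In the integral defining $\Psi$, change variables by dilating $\sigma$ about $0$ at the rate $-\lambda(X_c)$. Both $d\sigma$ and $r_\sigma^m|X_c|^{-m}$ are dilation invariant. Hence the Jacobian contributes only through the derivatives of $\zeta$ and $\eta$. By (3.2) and (3.4), this contribution is at most $C_*\delta^2$. Seen from the moving cell, $\Omega$ has velocity $-V_c$, where
$$V_c=(\lambda-\lambda(X_c))X.$$

Cells with $|x_\sigma|\ge4C$ do not move, and by (3.2) they contribute $O(C_*\delta\int|Y|\,d\mu)=O(1)$. Consider any other active $\sigma$, with $r=r_\sigma$ and $s\approx e^{-t}$, and put
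$$A_\sigma=r^{-m}\int\Big(1+\frac{|X-x_\sigma|}r\Big)^{-n-1}\max\Big\{1,\frac s{|X|}\Big\}^{m-1}|\nu_r|\,d\mu.$$
The regions $|X|\ll s$ and $|X|\gg s$ contribute $O(\tilde D(t)^{1/2})$. The region $|X|\approx s$ is bounded by the Hardy–Littlewood maximal function of $|\nu_r|1_{|X|\approx s}$, with respect to $\mu$, at any point of $S_\sigma\cap\partial\Omega$. The maximal theorem and (3.4) give
$$\int_{\text{active},\ s\approx e^{-t}}s^{-m}r^m\,d\sigma\lesssim1,\qquad\int_{\text{active},\ s\approx e^{-t}}A_\sigma^2s^{-m}r^m\,d\sigma\lesssim\tilde D(t).\tag{4.2}$$
We also have
$$|V_c|\lesssim s^{-m}(r+|X-x_\sigma|)\max\{1,s/|X|\}^{m-1}.$$
So, in the coordinates $\sigma$, the set $\Omega$ moves with speed $O(s^{-m}A_\sigma)$ in the norm $\|\cdot\|$. After integration over $q$ and summation over $i$, the error in (3.5) contributes $O(\tau\delta s^{-m}A_\sigma)$. For the main term at level $\ell$ there are two cases.

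If $A_\sigma>\theta_\ell\Delta_\ell$, then Lemma 3.4(1) bounds it by $O(\delta_\ell s^{-m}A_\sigma)$, which is $O(\tau s^{-m}A_\sigma^2)$.

If $A_\sigma\le\theta_\ell\Delta_\ell$, let $Z$ be the unit generator of dilations about the singular point, written in the coordinates $\sigma$. By (2.2), $N_{\Omega_\sigma}(Z)\lesssim\theta_\ell\Delta_\ell$. Lemma 3.1 shows that $Z$ is within $O(\theta_\ell)$ of $E_L$, so it is normal to the fibers up to $O(\theta_\ell)$. Thus $|X|$ oscillates by $O(\theta_\ell r)$ on the supports of $k_c$ and $\Xi_c$. The same applies to the higher cells that enter $\hat k_c$, and these are joined to $c$ by chains of bounded length. Hence $|V_c|\lesssim\theta_\ell rs^{-m}$ on $\operatorname{supp}\hat k_c$. By Lemma 3.4(1), the main term is $O(\delta_\ell\theta_\ell s^{-m}A_\sigma)$, which is $O(\tau\delta s^{-m}A_\sigma)$.

Minimality, (4.1) and (4.2) now give
$$\sum_{t=0}^TD(t)\lesssim1+\sum_{t=0}^T\big(\tau\delta\tilde D(t)^{1/2}+\tau\tilde D(t)\big).$$
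Since $\sum_0^T\tilde D\lesssim1+\sum_0^TD$, the claim follows by absorption. ∎

### 4.2 Instability

*Proof of Theorem 4.1.* By Proposition 4.2, some $t\in[T/3,2T/3]$ has $\tilde D(t)\lesssim\tau^2\delta^2$. Rescale by $e^t$. Then $\eta=1$ at all scales comparable to $1$, and the dilation field satisfies $N(X)\lesssim\tau\delta$ by (2.2).

*Step 1: choice of a level.* Choose an orthonormal basis $e_1,\dots,e_n$ of $\mathbb R^n$, each vector minimizing $N$ among unit vectors orthogonal to the preceding ones. One of the $n+1$ disjoint intervals $[\tau\delta_\ell,\Delta_\ell/\tau]$ contains none of the values $N(e_k)$. Fix this $\ell$, and let $L$ be spanned by the $e_k$ with $N(e_k)<\tau\delta_\ell$. For unit vectors $Z\in E_L$ and $b\in L^\perp$,
$$N(Z)\lesssim\tau\delta_\ell,\qquad N(b)\ge\Delta_\ell/\tau.\tag{4.3}$$
By Lemma 3.3 and compactness, $\|\Omega-\mathbf C\|$ tends to $0$ with $\delta$ for some model $(\mathbf C,L)$. Here $\mathbf C$ is not a half-space because $0$ is singular. From now on the base and the functions $\psi_a$ refer to this model.

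Let $\mathcal U=\{\sigma:|x_\sigma|\le\frac12,\ 1\le r_\sigma\le2\}$. For $\sigma\in\mathcal U$, choose a model from the net close to $\sigma^{-1}(\mathbf C,L)$. Then (A1)–(A3) hold for $\Omega_\sigma$. The linear map $a\mapsto\Theta_a$ goes from $\mathbb R^{d+2}$ to a space of dimension $d+1$, so it has a kernel. By (2.2), a net vector close to the kernel satisfies (A4). Thus
$$\sum_{i\in I_\ell}w_i(\Omega_\sigma)=1\qquad(\sigma\in\mathcal U).\tag{4.4}$$

Fix a compactly supported cutoff $\zeta$ on the base which equals $1$ on a neighborhood of the fibers of all cells of level $\ell$ with $\sigma\in\mathcal U$ and $w_c>0$. Call an active cell *local* if $\sigma$ lies in a fixed large compact set. By (F), this includes every cell that interacts with the fields $\psi_a$ over a neighborhood of $\operatorname{supp}\zeta$.

Consider a local cell of level $\ell$. By Lemma 3.1, (A2) and (4.3), the space $E$ of its model and $\sigma^{-1}E_L$ lie within $O(\varepsilon_\ell)$ of each other. So $\sigma^{-1}E_L$ has a basis $Z_\alpha+b_\alpha$ to which Lemma 3.2 applies. By the continuity in Lemma 2.1, on $\partial\Omega$ we have
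$$\Xi_c\cdot\nu=\chi_c\rho\psi_{a_c}+o(1),\qquad k_c=\chi_c\psi^*_{a_c}/\rho+o(1).\tag{4.5}$$
Here $\chi_c$ is a bump function on the base of width $O(\theta_\ell)$ and integral $1$, and the unit vector $a_c$ does not depend on $q$. For a local cell $c'$ of higher level, Lemma 3.1 shows, as in Proposition 4.2, that the base coordinates oscillate by $O(\theta_\ell)$ on $\operatorname{supp}\hat k_{c'}$.

*Step 2: the equation on a fiber.* Let $\Xi$ be supported in a fixed bounded set covered by flat balls of radius $\gtrsim1$. Sum (3.5) over all cells. Small active cells stay away from $\operatorname{supp}\Xi$, so the errors are summable as in Lemma 3.3. Lower levels contribute forces of size $O(\delta_{\ell-1})$. Along the flow of $\Xi$ we obtain
$$\tfrac d{ds}(P+\Psi)=P'[\Xi]+\langle F_{\ge\ell},\Xi\cdot\nu\,\mu\rangle+O(\tau\delta_\ell)\int|\Xi\cdot\nu|\,d\mu.\tag{4.6}$$
The function on the left is Lipschitz in $s$, and the estimate holds for its upper and lower derivatives.

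For a local cell of level $\ell$, put $G_c^+=G_c+\langle F_\ell,\xi_c\rangle$. Minimality, (4.6) and Lemma 3.2 give
$$G_c^+=-K_{\mathbf b}(\Omega_\sigma)+O(\tau\delta_\ell).\tag{4.7}$$

Suppose $w_c>0$, and let $\pi$ range over a fixed neighborhood of the identity in the group generated by $E_L$. By (4.3), $\|\Omega_{\pi\sigma}-\Omega_\sigma\|\lesssim\tau\delta_\ell$. So (4.7) holds for $(\pi\sigma,i,q)$ with the same $\mathbf b$. By Lemma 3.4(2) and (4), replacing $\sigma$ by $\pi\sigma$ changes $G_c^+$ by $O(\tau\delta_\ell)$ in $L^1(\mathcal Q)$.

Now average $K_{\mathbf b}(\Omega_{\pi\sigma})$ over $\pi$ against a fixed smooth probability density. The result has the form $\sum\langle\bar\varphi_\alpha,(Z_\alpha+b_\alpha)\cdot\nu\,\mu\rangle$, evaluated on $\Omega_\sigma$. If $\mathbf b=0$, the group acts simply transitively on the base of the cell. All derivatives of $\chi_q$ can then be moved onto the density, and $\|\bar\varphi_\alpha\|_{C^1}\lesssim1$. For general $\mathbf b$ these norms change by at most $C_\theta\varepsilon_\ell$. By (2.2) and (4.3), the average is $O(\tau\delta_\ell)$. Therefore
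$$\int_{\mathcal Q}|G_c+\langle F_\ell,\xi_c\rangle|\,dq\lesssim\tau\delta_\ell.\tag{4.8}$$

*Step 3: most cells sit on the ridge.* For bounded functions $a,a'$ from a fixed compact part of the base to $\mathbb R^{d+2}$, put $u_a=\rho\psi_a\mu$ and
$$\mathcal H(a,a')=\int Q(\psi_a,\psi_{a'})\,dq+B_{>\ell}(u_a,u_{a'}).$$
Let $\phi\ge0$ be a function on the base with bounded Lipschitz norm. It is constant up to $O(\theta_\ell)$ on the support of each higher $\hat k_{c'}$. Since $\beta''\le\tau$, Lemmas 2.1 and 3.4(1) give
$$\mathcal H(a,\phi a)\le-c_0\int\phi|a|^2dq+C\tau\sup|a|^2.\tag{4.9}$$

Let $\mathbf a=\int f_c\chi_ca_c\,dc$, integrated over the local cells of level $\ell$. Then $|\mathbf a|\lesssim\delta_\ell$. By (4.5) and the definition of $\hat k_c$,
$$\langle F_\ell,u_{a'}\rangle=\mathcal H(\mathbf a,a')+o(1)\delta_\ell\sup|a'|$$
for $a'$ supported near $\operatorname{supp}\zeta$.

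Let $\zeta_c$ be the value of $\zeta$ at the center of $\chi_c$. Since $\beta$ is even and non-increasing on $[0,\infty)$, we have $f_cG_c\le0$. By (4.8) and (4.9),
$$0\ge\int\zeta_cf_cG_c\,dc=-\mathcal H(\mathbf a,\zeta\mathbf a)+O(\tau\delta_\ell^2)\ge c_0\int\zeta|\mathbf a|^2dq-C\tau\delta_\ell^2.$$

Now let $\sigma\in\mathcal U$ and $w_c>0$. Testing $F_\ell$ with $a'=\int_{\mathcal Q}\pm\chi_ca_c\,dq$ bounds $\int_{\mathcal Q}|\langle F_\ell,\xi_c\rangle|\,dq$ by $C\int\zeta|\mathbf a|\,dq+C\tau\delta_\ell$. Together with (4.8), this yields
$$\int_{\mathcal Q}|G_c|\,dq\lesssim\tau^{1/2}\delta_\ell.\tag{4.10}$$

*Step 4: a competitor.* Fix a smooth function $\phi_0\ge0$, not identically zero, supported in $\mathcal Q$. For $\sigma\in\mathcal U$ and $w_c>0$, the function $\int\phi_0(q)\chi_c\,dq$ is within $O(\theta_\ell)$ of a rescaled copy $\phi$ of $\phi_0$, supported where $\zeta=1$. By (4.5) and (4.9),
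$$\int_{\mathcal Q}\phi_0(q)\langle\hat k_c,u_{\zeta a_c}\rangle\,dq=\mathcal H(\zeta a_c,\phi\zeta a_c)+O(\tau)\le-c_1.$$
By the Cauchy–Schwarz inequality and (4.4), some standard basis vector $a$ of $\mathbb R^{d+2}$ satisfies
$$\int_{\sigma\in\mathcal U}w_c\langle\hat k_c,u_{\zeta a}\rangle^2\,dc\ge c_2.\tag{4.11}$$
The positive constants $c_1,c_2$ depend only on $n$, and in particular not on $\Lambda$.

Let $\Omega_s$ be the image of $\Omega$ under the flow of $\Xi=\zeta\rho\psi_a\mathbf n$, for $|s|\le s_0=\delta_\ell/C$. The second derivative of $P(\Omega_s)$ is at most a constant $C_0(n)$.

By Lemma 3.4, a cell with $|G_c|\le\delta_\ell/2$ at $s=0$ keeps $|G_c|\le\delta_\ell$, so $\beta''=-\Lambda$ there throughout. By (4.10), the other cells in (4.11) have total weight $O(\tau^{1/2})$. The weights and the pairings in (4.11) change by $O(\tau)$ along the flow. Everywhere else, and at all higher levels, we use $\beta''\le\tau$. By Lemma 3.4(4), the Lipschitz function
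$$J(s)=P'(\Omega_s)[\Xi]+\langle F_{\ge\ell}(\Omega_s),\Xi\cdot\nu_s\,\mu_s\rangle$$
satisfies $J'\le C_0-\Lambda c_2/2+C\tau^{1/2}$. We choose $\Lambda$, and then $\tau$, so that this is at most $-1$. Integrating (4.6) gives
$$(P+\Psi)(\Omega_{s_0})+(P+\Psi)(\Omega_{-s_0})-2(P+\Psi)(\Omega)\le-s_0^2+C\tau\delta_\ell s_0<0.$$
This contradicts minimality. ∎

## 5 Smooth separating hypersurfaces

*Proof of Theorem 1.5.* Let $\mathcal B(\Omega)=P(\Omega)-\int_\Omega h$. Choose collars of $\partial_\pm V$ whose parallel hypersurfaces all satisfy the strict boundary inequalities. By the divergence theorem, filling in a collar of $\partial_-V$ within this range, or removing one of $\partial_+V$, strictly lowers $\mathcal B$ unless it changes nothing. We minimize among sets which contain the first quarter of the collar of $\partial_-V$ and avoid that of $\partial_+V$.

*Step 1: regular minimizers.* For an orthonormal frame $O$ at $x\in V$ and a small $r$, put
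$$\Omega_\sigma=\{X\in\mathbb R^n:|X|\le r^{-1/2},\ \exp_x(rOX)\in\Omega\}.$$
Define $\Psi_V$ by the formula for $\Psi$, with $U_c(\Omega)=U_{(1,i,q)}(\Omega_\sigma)$. We replace $\eta(r)$ by $\eta(r/r_0)$ for a small $r_0$, and let $x$ range over the complement of the half collars.

By (3.2), $\Psi_V$ is continuous in $L^1$, so $\mathcal B+\Psi_V$ has a minimizer $\Omega$. For small $r_0$, the term $\Psi_V$ does not see the first third of the collars. The barrier argument therefore keeps $\partial\Omega$ away from the constraint.

The proof of Lemma 3.3 applies in normal coordinates, for balls of radius $s$ at most a fixed small $s_V$. It gives (3.3) with $\kappa=C_*\delta+O(s)$, and $|H-h|\le C_*\delta/s$ near the center of a flat ball of radius $s$. Moreover, $|\Psi_V(\Omega)|\le C_*\delta^2P(\Omega)$ by (3.4). Since $\Psi_V\le0$, the minimizers subconverge to minimizers of $\mathcal B$ as $\delta\to0$, uniformly in $T$ and $r_0$. The density bounds make the boundaries converge as well. For small $\delta$ they therefore have positive distance from the half collars.

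Fix such a $\delta$, and $T$. Suppose that there were singular points for a sequence $r_0\to0$, and rescale by $1/r_0$ about them. The usual comparison argument shows that a subsequence converges to a minimizer of $P+\Psi$ in $\mathbb R^n$. It applies because (3.2) gives continuity of $\Psi$ and a uniform bound for remote cells. The origin is singular for the limit, since a regular point has arbitrarily flat balls. This contradicts Theorem 4.1.

Letting $\delta\to0$, with the ratios of Section 3.1 fixed and $r_0$ sufficiently small, we obtain compact separating hypersurfaces $\Sigma_k$ of class $C^1\cap W^{2,p}$ for all $p<\infty$.

*Step 2: two inequalities.* For $x\in\Sigma_k$, let $\varrho(x)$ be the supremum of the radii $s\le s_V$ of flat balls centered at $x$. By (F), we may replace $\varrho$ by a comparable $1$-Lipschitz function. We have $\sup\varrho|H-h|\to0$.

Given points $x_k\in\Sigma_k$, pass to a subsequence. If $\varrho(x_k)$ is bounded below, the hypersurfaces converge to the boundary of a minimizer of $\mathcal B$. Otherwise, after rescaling by $1/\varrho(x_k)$, they converge to a perimeter minimizing boundary in $\mathbb R^n$ which is not a hyperplane. By elliptic estimates, the convergence is graphical and strong in $W^{2,p}$ on bounded sets where the rescaled $\varrho$ is bounded below.

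In the second case, the regular part of the limit is connected [2] and analytic, so $A$ vanishes on no open set. By compactness and the Poincaré inequality, the following estimate holds uniformly on the discs $\Sigma_k\cap B_{\varrho(x)/C}(x)$ for large $k$. Summing over a Whitney cover gives it on $\Sigma_k$:
$$\int\varrho^{-2}\varphi^2\le C_V\int|\nabla\varphi|^2+(1+|A|^2)\varphi^2.\tag{5.1}$$

Next, for every $\varepsilon>0$ and all large $k$,
$$S(\varphi):=\int|\nabla\varphi|^2-\big(|A|^2+\operatorname{Ric}(\nu,\nu)+\partial_\nu h\big)\varphi^2\ge-\varepsilon\int\varrho^{-2}\varphi^2.\tag{5.2}$$
To see this, take a partition $\sum\phi_i^2=1$ with $\sum|\nabla\phi_i|^2\le\frac\varepsilon2\varrho^{-2}$. It is obtained by cutting off first slowly in $\log\varrho$, and then in space at a scale much larger than $\varrho$. On each support, the values of $\varrho$ are comparable, and the diameter is at most a multiple of them, with constants depending on $\varepsilon$. The limits described above are stable on their regular parts. So, by compactness, (5.2) holds with $\varepsilon/2$ for each $\phi_i\varphi$. It remains to use
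$$S(\varphi)=\sum S(\phi_i\varphi)-\int\sum|\nabla\phi_i|^2\varphi^2.$$

*Step 3: the conformal Laplacian.* Put $c_m=4(m-1)/(m-2)>2$. Define $\operatorname{scal}_{\Sigma_k}$ by the Gauss equation. Then
$$\int c_m|\nabla\varphi|^2+\operatorname{scal}_{\Sigma_k}\varphi^2=2S(\varphi)+\int(c_m-2)|\nabla\varphi|^2+\big(\operatorname{scal}+H^2+|A|^2+2\partial_\nu h\big)\varphi^2.$$
We have $|A|^2\ge H^2/m$ and $\sup\varrho|H-h|\to0$. By the hypothesis on $h$, the last bracket is at least $t(1+|A|^2)-\varepsilon\varrho^{-2}$ for large $k$, with a fixed $t>0$ and arbitrarily small $\varepsilon$. By (5.1) and (5.2), the quadratic form is coercive for large $k$.

Coercivity persists under approximation of $\Sigma_k$ by smooth hypersurfaces in $W^{2,p}$ with $p>m$. Such an approximation still separates $\partial_-V$ from $\partial_+V$. On each component, the first eigenfunction of the conformal Laplacian gives a conformal psc metric. ∎

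## 6 Codimension one obstructions

We use the following form of the surgery theorem [10, Theorem 1.5]. Let $B\to BO(n)$ be a fibration with $n\ge6$. Let $M_0,M_1$ be closed $(n-1)$-manifolds with $B$-structures which are $B$-cobordant, and suppose that $M_1\to B$ is $2$-connected. If $M_0$ admits a psc metric, then so does $M_1$.

*Proof of Theorem 1.3.* Pass to the cover of $X$ with fundamental group $\pi_1M$. Then $M$ separates $X$, and its signed distance function $x$ is proper. Let $X\to B\to BO(n)$ be the second Moore–Postnikov factorization of the tangent bundle. We have $\pi_1B=\pi_1M$, and $\pi_2B$ is the image of $w_2\colon\pi_2X\to\mathbb Z/2$. By the hypothesis on universal covers, $M\to B$ is $2$-connected.

Put $a=\tan(nd/4)$ and suppose that $\operatorname{scal}\ge-n(n-1)a^2$ everywhere. By continuity, $\operatorname{scal}\ge0$ on $\{|x|\le d/2+\varepsilon\}$ for some $\varepsilon>0$. Thus $\operatorname{scal}\ge n(n-1)s(x)$, where
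$$s(t)=\begin{cases}1,&|t|\le d/2,\\0,&d/2<|t|\le d/2+\varepsilon,\\-a^2,&|t|>d/2+\varepsilon.\end{cases}$$
The odd solution of $u'=\frac n2(u^2+s)$ equals $a$ at $d/2$ and exceeds $a$ at $d/2+\varepsilon$. It therefore blows up in finite time.

This behavior is stable under perturbation. For small $\varepsilon'>0$, choose a smooth approximation $\tilde x$ of $x$ with $|\nabla\tilde x|\le1+\varepsilon'$. Choose a smooth even approximation $\tilde s$ of $s$ with $\tilde s(\tilde x)\le s(x)$. The odd solution of
$$u'=(1-2\varepsilon')\tfrac n2(u^2+\tilde s)$$
has $u'>0$ and blows up at finite times $\pm t_\infty$. After a small shift of $\tilde x$, these are regular values. The function $h=-(n-1)u(\tilde x)$ satisfies
$$\operatorname{scal}+\tfrac n{n-1}h^2-2|\nabla h|\ge n(n-1)(u^2+\tilde s)\big(1-(1+\varepsilon')(1-2\varepsilon')\big)>0.$$
For $t_1$ slightly less than $t_\infty$, it also satisfies the boundary conditions of Theorem 1.5 on $V=\tilde x^{-1}[-t_1,t_1]$.

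We obtain a separating psc hypersurface $\Sigma$. Both $\Sigma$ and $M$ are $B$-cobordant to a regular level set of $\tilde x$ far on the negative side. If $\Sigma$ is empty, replace it by a small sphere. By the surgery theorem, $M$ admits a psc metric, a contradiction. ∎

*Proof of Corollary 1.4.* We may assume that $M$ is connected and has no psc metric. A complete psc metric on $M\times\mathbb R$ would, after rescaling, contradict Theorem 1.3 for small $d$. Passing to a cover, we see that $M\times S^1$ has no psc metric either. The converse implication of $S^1$-stability is given by the product metric.

Suppose that $V=M\times[-1,1]$ has $\operatorname{scal}\ge n(n-1)$ and width at least $2\pi/n$. Extend the metric to a complete one on $M\times\mathbb R$ with scalar curvature bounded below. The preceding proof applies unchanged with $x$ equal to the signed distance to $\partial_-V$ minus $\pi/n$, for every $d<2\pi/n$. Letting $d\to2\pi/n$ contradicts the lower bound.

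Finally, a complete metric on $M\times\mathbb R^2$ contains bands $(M\times S^1)\times[r_1,r_2]$ of arbitrarily large width. Since $M\times S^1$ has no psc metric, the band width estimate excludes uniformly positive scalar curvature. ∎

**Remark 6.1.** On $\mathbb R\times T^{n-1}$, the metric $dx^2+e^{-2\int u}g_{\mathrm{flat}}$ has scalar curvature $(n-1)(2u'-nu^2)$. Let $u$ be odd and non-decreasing, equal to $\tan(nx/2)$ for $|x|\le d/2$, and bounded by $\tan(nd/4)+\varepsilon$. The metric then satisfies the hypotheses of Theorem 1.3 and has $\operatorname{scal}\ge-n(n-1)(\tan(nd/4)+\varepsilon)^2$. So the constant cannot be improved.

## 7 Limitations and open problems

### 7.1 Low dimensions

The assumption $n\ge6$ enters only through the surgery theorem. For $n=5$, Theorem 1.3 is false. For orientable $M$ of dimension at most $3$, the estimate on $M\times\mathbb R$ follows from [27]; see the discussion in [6]. We do not treat non-orientable manifolds in these dimensions.

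### 7.2 Generic regularity

The hypersurfaces of Section 5 are not minimal. Their mean curvature differs from $h$ by a term that is small only relative to the local regularity scale. Our argument therefore does not show that area-minimizing hypersurfaces are smooth for generic metrics, which is known up to ambient dimension $11$ [9].

### 7.3 Families

We obtain a psc metric on $M$ only through a cobordism. It would be interesting to know whether the construction can be carried out in families, and what it then implies about spaces of psc metrics on $M$ and $M\times\mathbb R$.
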